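\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Or}{\mathrm{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
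\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\St}{St}

\begin{document}
\title[The discrete spectrum of classical symmetric spaces]{A Langlands classification of the discrete spectrum of classical $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a unitary, special orthogonal or symplectic group over a $p$-adic field ($p\neq2$), and let $H$ be the fixed group of an arbitrary involution $\theta$. We classify the relative discrete series of $H\bs G$, with multiplicities and formal degrees, in terms of the tempered relative discrete series of $\theta$-stable Levi subgroups. The construction works for every reductive group with compact centre. We show that it is not exhaustive for a quaternionic form of $\SO_{10}$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
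\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ odd. Let $G$ be a connected reductive group over $F$ with compact centre, $\theta$ an involution of $G$, and $H=G^\theta$. An irreducible subrepresentation of $L^2(H\bs G)$ is called a \emph{relative discrete series} (RDS). The rest of $L^2(H\bs G)$ is induced from the RDS of Levi subgroups \cite{De,SV}, so finding the RDS is the central problem of harmonic analysis on $H\bs G$. For real groups it was solved by Flensted-Jensen and Oshima--Matsuki \cite{FJ,OM}.

Over $F$, an $H$-distinguished discrete series of $G$ is an RDS \cite{KT}. Smith \cite{Sm1,Sm2} found further RDS for three quotients of general linear groups by inducing from $\theta$-stable parabolic subgroups, as Murnaghan \cite{Mu} had done for relatively supercuspidal representations. He asked in \cite{Sm2} for a recipe valid for all symmetric spaces. His three spaces are tempered, and Beuzart-Plessis \cite{BP1,BP2} has determined the Plancherel formula for two of them. For non-tempered spaces the literature contains the case $\Sp_{2n}\bs\GL_{2n}$ \cite{Sm3,LO} and some cases, mostly of small rank, reached by theta correspondences \cite{GG}.

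This paper determines the non-tempered RDS of every symmetric space of a classical group. Let $Q=LU$ be a parabolic subgroup with $Q$ and $L$ both $\theta$-stable. We call $Q$ \emph{critical} if $\theta$ is trivial on the split centre of $L$ and the character $\delta_{Q\cap H}\delta_Q^{-1/2}$ of $L^\theta$ extends to a positive character $\nu_Q$ of $L$ that is strictly dominant for $Q$. The extension is then unique. For $\tau$ an irreducible tempered representation of $L$, let $\mathcal L(Q,\tau\nu_Q)$ be the Langlands quotient of $\iota_Q^G(\tau\nu_Q)$, and let $m_L(\tau)$ be the multiplicity of $\tau$ as a subrepresentation of $L^2(L^\theta\bs L)$.

\begin{thm*}[Theorem \ref{main}]
Let $G\neq\SO_{1,1}$ be a unitary, special orthogonal or symplectic group, quasi-split or not, and let $\theta$ be any involution of $G$. Then
\[
L^2_{\mathrm{disc}}(H\bs G)\ \cong\ \bigoplus_{Q}\ \bigoplus_{\tau\ \mathrm{tempered}} m_L(\tau)\,\mathcal L(Q,\tau\nu_Q),
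\]
where $Q$ runs over the $H$-conjugacy classes of critical parabolic subgroups.
\end{thm*}

The embeddings into $L^2(H\bs G)$ are integrals over $(Q\cap H)\bs H$, and they preserve formal degrees (Theorem \ref{degree}). The characters $\nu_Q$ that can occur are as follows. Each row includes all rational forms covered by the theorem, $a\geq b$, all displayed exponents are positive, and the factor $|\det|^{1/2}$ may be absent.
\[
\begin{array}{l|l|l}
(G,H)&\nu_Q\text{ on the general linear factors of }L&\kappa\\ \hline
(\SO_{a+b},\mathrm S(\Or_a\times\Or_b))&|\cdot|^{\kappa},\ |\cdot|^{\kappa-1},\dots,|\cdot|^{\kappa-r+1}&(a-b-2)/2\\
(\Un_{a+b},\Un_a\times\Un_b)&|\cdot|^{\kappa},\ |\cdot|^{\kappa-1},\dots,|\cdot|^{\kappa-r+1}&(a-b-1)/2\\
(\Sp_{2a+2b},\Sp_{2a}\times\Sp_{2b})&|\cdot|^{\kappa},\ |\cdot|^{\kappa-1},\dots,|\cdot|,\ |\det|^{1/2}&a-b\\
(\Un_{2n},\Sp_{2n}),\ (\SO_{2n},\GL_n)&|\det|^{1/2}&\\
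(\Un_n,\Or_n),\ (\Sp_{2n},\GL_n)&\text{none}&
\end{array}
\]
For the Grassmannians of non-degenerate subspaces, Witt's theorem turns this into the following statement.

\begin{cor*}
Let $V=V_+\oplus V_-$ be an orthogonal decomposition of a quadratic or Hermitian space, with $\dim V_+\geq\dim V_->0$, and let $H$ be its stabilizer. The non-tempered RDS of $H\bs G$ are exactly the Langlands quotients of
\[
|\cdot|^{\kappa}\times\dots\times|\cdot|^{\kappa-r+1}\rtimes\tau_0,\qquad 1\leq r<\kappa+1,
\]
where $r$ is at most the Witt index of $V_+$ and $\tau_0$ is a tempered RDS of the space obtained by removing $r$ hyperbolic planes from $V_+$. The multiplicity is that of $\tau_0$.
\end{cor*}

The same string of exponents appears in theta lifts of tempered representations \cite{AG}, but our argument does not go through theta correspondences. Its main tool is an inequality (Proposition \ref{key}). If a square integrable form on an induced representation involves an orbit that is not $\theta$-stable, then the inducing exponent lies strictly below an explicit number attached to the orbit. For classical groups the remaining interval is too short to contain the exponent of an RDS.

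\begin{rmk}
As in the Langlands classification, tempered representations are the input. The term $Q=G$ is the tempered part of the discrete spectrum, and we do not parametrize it further. In \S\ref{limits} we show by examples that ``tempered'' cannot be replaced by ``discrete series'', and that the theorem is false for a quaternionic form of $\SO_{10}$.
\end{rmk}

Sections \ref{notation} and \ref{background} fix notation and recall the criterion of Kato and Takano. Section \ref{orbits} studies $H$-orbits of parabolic subgroups. Section \ref{rds} contains the construction and the proof of exhaustion. Two technical proofs are postponed to Section \ref{technical}.

\section{Notation and preliminaries}\label{notation}

Let $\varpi$ be a uniformizer of $F$ and $q$ the order of the residue field. Groups and cocharacters are defined over $F$, and groups are identified with their $F$-points. Lie algebras are written in fraktur. We allow $\theta=1$. Until \S\ref{classical}, $G$ is any connected reductive group.

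The split centre of $L$ is $A_L$, the modular character of $R$ is $\delta_R=|\det\mathrm{Ad}_{\mathfrak r}|$, and a bar denotes an opposite parabolic subgroup or its radical. Induction $\iota_Q^G$ and Jacquet modules are normalized. For a cocharacter $y$, put $\dot y=y(\varpi)$, and let $P(y)$ be the parabolic subgroup on whose Lie algebra $y$ has weights $\geq0$. We call $y$ \emph{$\theta$-split} if $\theta y=-y$. For a character $\omega$, define $\re\omega$ by $|\omega(\dot y)|=q^{-\ip{\re\omega}{y}}$. We identify a positive character with its real part.

\subsection{Exponents of induced representations}
The Geometric Lemma \cite{BZ2} and Casselman's criterion for temperedness give the following.

\begin{lem}\label{geom}
Let $Q=LU$, let $\tau$ be an irreducible tempered representation of $L$, and let $\nu$ be a positive character of $L$. Let $P(y)=MN$. Each $P(y)$-orbit on $Q\bs G$ is the union of the $N$-translates of its $y$-fixed points, and contains a point $Qg$ with $gyg^{-1}$ in $L$. The exponents $\omega$ of the corresponding subquotient of $(\iota_Q^G(\tau\nu))_N$ satisfy $\ip{\re\omega}{y}\geq\ip{\nu}{gyg^{-1}}$.
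\end{lem}

\subsection{Invariant forms on induced representations}\label{leading}
Let $\lambda\neq0$ be an $H$-invariant linear form on $\iota_Q^G\sigma$. Its support is a closed $H$-stable subset of $Q\bs G$. There are finitely many $H$-orbits on $Q\bs G$ \cite{HW}, and they are locally closed. Call an orbit \emph{leading} if it is an open subset of $\supp\lambda$. The union of the leading orbits is dense in $\supp\lambda$.

Conjugating $(Q,\sigma)$ does not change the induced representation, so any given leading orbit may be taken to be $Q\bs QH$. By \cite[Lemma 2.4]{HW} we may also choose $L$ to contain a $\theta$-stable maximal split torus $A_0$ of $G$. We then say that $\lambda$ is \emph{in leading position}. There is an open $H$-stable set $\Omega$ that meets $\supp\lambda$ exactly in $Q\bs QH$. By \cite[Proposition 2.29]{BZ1} there is a nonzero $\ell\in\Hom_{Q\cap H}(\delta_Q^{1/2}\sigma,\delta_{Q\cap H})$ such that
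\begin{equation}\label{orbitint}
\lambda(f)=\int_{(Q\cap H)\bs H}\ell(f(h))\,dh\qquad\text{for all $f$ supported in }\Omega .
\end{equation}

\section{Background: the criterion of Kato and Takano}\label{background}

An $H$-invariant form $\lambda$ on $\pi$ is \emph{square integrable} if every function $g\mapsto\lambda(\pi(g)v)$ lies in $L^2(H\bs G)$. These forms make up $\Hom_G(\pi,L^2(H\bs G))$. The image of a standard module in $L^2(H\bs G)$ is unitary, hence semisimple. Therefore \emph{a standard module and its Langlands quotient have the same square integrable forms}.

\begin{defn}
A linear form $\lambda$ on $\pi$ is \emph{decaying} if, for every nonzero $\theta$-split $y$ and every vector $v$,
\begin{equation}\label{decay}
\delta_{P(y)}^{-1/2}(\dot y^n)\,\lambda(\pi(\dot y^n)v)\longrightarrow0\qquad(n\to+\infty).
\end{equation}
\end{defn}

Suppose that $\pi$ has finite length and a central character. If $\theta$ is nontrivial on $A_G$, then $\pi$ has no nonzero decaying form, as one sees by taking a central $y$ and its negative. We use \cite[Proposition 3.3, Theorem 4.7]{KT} in the following form. Part (1) is also due to Lagier \cite{La}.

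\begin{thm}[Kato--Takano]\label{KT}
Let $\lambda$ be an $H$-invariant form on such a $\pi$.
\begin{enumerate}
\item Let $y$ be $\theta$-split and $P(y)=MN$, with $M$ the centralizer of $y$. There is an $M^\theta$-invariant form $\lambda_N$ on $\pi_N$ such that the sequence \eqref{decay} equals $\lambda_N(\pi_N(\dot y^n)\bar v)$ for large $n$. Here $\bar v$ is the image of $v$.
\item If $\theta$ is trivial on $A_G$, then $\lambda$ is square integrable if and only if it is decaying.
\end{enumerate}
\end{thm}

Indeed, their criterion asks that $\ip{\re\omega}{y}>0$ whenever $\lambda_N$ is nonzero on the generalized $\omega$-eigenspace. By (1), this is \eqref{decay}.

\section{Symmetric spaces and parabolic subgroups}\label{orbits}

\subsection{The weight of an orbit}
Let $Q=LU$, where $L$ contains a $\theta$-stable maximal split torus $A_0$. Put
\[
\gamma=\tfrac12\sum\tr(\theta\,|\,\fg_\alpha)\,\alpha,
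\]
the sum being over the $\theta$-fixed roots $\alpha$ of $A_0$ in $U$. This $\theta$-invariant weight also governs the integrability of matrix coefficients over $H$ in \cite{GO}.

The group $R=(L\cap\theta Q)U$ is parabolic, with Levi factor $M=L\cap\theta L$, and its radical has the same $\theta$-fixed roots as $U$. For a cocharacter $y$ of $A_0$, let $\fg_{i,j}$ be the subspace of $\fg$ on which $y$ has weight $i$ and $\theta y$ has weight $j$. Then
\begin{equation}\label{gamma}
\ip{\gamma}{y}=\tfrac12\sum_{i>0}i\,\tr(\theta\,|\,\fg_{i,i})\qquad\text{if }R\subset P(y).
\end{equation}
The next lemma is a form of Offen's analysis of a single orbit \cite{Of}.

\begin{lem}\label{orbit}
The form $\ell$ of \eqref{orbitint} factors through the Jacquet module $\sigma_{L\cap\theta U}$. There it transforms under $M^\theta$ by a positive character $\chi$, and $\ip{\chi}{z}=\ip{\gamma}{z}$ for every $\theta$-fixed cocharacter $z$ of $A_M$.
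\end{lem}

\begin{proof}
If $X\in\mathfrak l\cap\theta\fu$, then $\exp(X+\theta X)$ is a unipotent element of $Q\cap H$ with image $\exp X$ in $L$. So $\ell$ factors as claimed, and $\chi=\delta_{Q\cap H}\delta_R^{-1/2}$. Put $\fs=\fq\cap\theta\fq$. Then $\fq\cap\fh=\fs^\theta$ and $\mathfrak r=\fs\oplus(\fu\cap\theta\bar\fu)$. The roots of the last summand are permuted by $\alpha\mapsto-\theta\alpha$, so $\ad z$ has trace zero on it. Hence
\[
\ip{\chi}{z}=\tr(\ad z\,|\,\fs^\theta)-\tfrac12\tr(\ad z\,|\,\fs)=\tfrac12\tr(\theta\circ\ad z\,|\,\fs)=\ip{\gamma}{z}.\qedhere
\]
\end{proof}

\begin{prop}\label{key}
Let $\lambda$ be a square integrable form on $\iota_Q^G\sigma$ in leading position, and suppose that $A_L$ acts on $\sigma$ by a character $\omega$. Let $y$ be a cocharacter of $A_L$ with $Q\subset P(y)$. Then
\[
\ip{\re\omega}{y}\leq\ip{\gamma}{y},
\]
and equality holds if and only if $\theta y=y$.
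\end{prop}

If $\theta y=y$, this follows from Lemma \ref{orbit}. The other case is proved in \S\ref{keyproof}.

\subsection{$\theta$-stable parabolic subgroups}
Let $Q$ be $\theta$-stable. Its Levi factors form a torsor under $U$, and $H^1(\Z/2,U')$ is trivial for every $\theta$-stable unipotent group $U'$. So $Q$ has a $\theta$-stable Levi factor $L$, unique up to $U^\theta$. The same argument, applied to the Levi factors that contain a given $\theta$-split cocharacter of $Q$, shows that this cocharacter is $U^\theta$-conjugate into $L$.

The orbit $Q\bs QH$ is compact. Put $\chi_Q=\delta_{Q\cap H}\delta_Q^{-1/2}$. For $\ell\in\Hom_{L^\theta}(\sigma,\chi_Q)$, the integral \eqref{orbitint} defines a form $\ell^G$ on all of $\pi=\iota_Q^G\sigma$. An invariant form supported on the $\theta$-fixed points of $Q\bs G$ is uniquely a sum of such forms, one for each $H$-class of $\theta$-stable conjugates of $Q$.

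Part (2) of the next lemma is an analogue of a result of Smith \cite{Sm4} on relatively supercuspidal forms.

\begin{lem}\label{cell}
Let $\lambda$ be an invariant form supported on the $\theta$-fixed points, with component $\ell^G$ on $Q\bs QH$.
\begin{enumerate}
\item If $f$ is supported in $Q\bar U$ and $l\in L$, then
\[
\lambda(\pi(l)f)=\delta_Q^{1/2}(l)\int_{\bar U^\theta}\ell\big(\sigma(l)f(l^{-1}ul)\big)\,du .
\]
\item If $\lambda$ is decaying, then $\ell$ is a decaying form on $\sigma$.
\item If $\ell$ is decaying, then \eqref{decay} holds for $\lambda$ whenever $y$ lies in $L$ and the vector is supported in $Q\bar U$.
\end{enumerate}
\end{lem}

\begin{proof}
For $u\in\bar U$, the point $Qu$ is $\theta$-fixed only if $u\in\bar U^\theta$. This gives (1).

Let $y$ be $\theta$-split in $L$, and let $d_j$ be the dimension of its $j$-th weight space in $\bar\fu$. Using $\theta$ and duality, $d_j=d_{-j}$, and $\fu$ has the same weight multiplicities. In particular $\delta_Q(\dot y)=1$. For $j>0$, the $\theta$-fixed vectors in weights $\pm j$ are the $X+\theta X$ with $X$ of weight $j$. So for any compact open neighbourhood $C$ of $1$ in $\bar U$, exponential coordinates give
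\[
\vol(\bar U^\theta\cap\dot y^nC\dot y^{-n})\asymp q^{-n\sum_{j>0}jd_j}=\big(\delta_{P(y)}/\delta_{P(y)\cap L}\big)^{1/2}(\dot y^n)\qquad(n\geq0).
\]
Now (2) follows from (1) by taking $f|_{\bar U}=1_C\,v$. Part (3) follows because $f|_{\bar U}$ has compact support and takes finitely many values.
\end{proof}

\subsection{Classical symmetric spaces}\label{classical}
Let $E$ be $F$ or a quadratic extension of $F$. Let $V$ be an $E$-space with a non-degenerate form, symmetric or alternating if $E=F$ and Hermitian otherwise. Let $G=G(V)$ be the identity component of the isometry group. Every involution of $G$ is conjugation by a similitude $J$, linear or conjugate-linear, with $J^2$ scalar \cite[\S26]{KMRT}.

If $J$ can be scaled to be $E$-linear with $J^2=1$, we do so, with the sign chosen so that $\tr J\geq0$. We then write $V_\pm$ for its eigenspaces and put $t(X)=\tr_E(J|X)$ for a $J$-stable subspace $X$. Otherwise we put $t(X)=0$. Let $T=t(V)$. If $T>0$, the multiplier of $J$ cannot be $-1$, so $V_+\perp V_-$. Define $\eta\in\{0,\pm1\}$ as follows.
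\begin{itemize}
\item If $E=F$, scale $J$ over $\bar F$ so that $J^2=1$, and let $\mu=\pm1$ be its multiplier. Put $\eta=\epsilon\mu$, where $\epsilon=1$ for an alternating form and $\epsilon=-1$ for a symmetric one.
\item If $E\neq F$ and $J$ is linear, put $\eta=0$.
\item If $J$ is conjugate-linear, the bilinear form $\ip{u}{Jv}$ is alternating or symmetric. Put $\eta=1$ or $\eta=-1$ respectively.
\end{itemize}
Thus $\eta=1$ for the forms of $(\Sp,\Sp\times\Sp)$, $(\SO,\GL)$ and $(\Un,\Sp)$. Finally, put
\[
\kappa=\tfrac12(T-1+\eta).
\]

A \emph{cocharacter of} an isotropic subspace $W$ is one with weights $1,0,-1$ on the summands of a Witt decomposition $V=W\oplus V'\oplus W^*$. A representation $\xi|\det|_E^e$ of $\GL(W)$, with $\xi$ unitary and $e$ real, has \emph{exponent} $e$. The real part of its central character takes the value $[E:F]\,e\dim W$ on a cocharacter of $W$.

\begin{lem}\label{trace}
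Let $y$ be a cocharacter of $W$ that commutes with $\theta y$. Put $t=t(W\cap JW)$ and $w=\dim(W\cap JW^\perp)$. Then
\[
\sum_{i>0}i\,\tr(\theta\,|\,\fg_{i,i})=[E:F]\,\big(t(T-t)+\eta w\big).
\]
\end{lem}

\begin{proof}
Grade $V=\bigoplus V_{i,j}$ by $(y,\theta y)$, so that $JV_{i,j}=V_{j,i}$. Let $b=\dim V_{1,1}$ and $c=\dim V_{1,0}$. Then $t=t(V_{1,1})$ and $w=b+c$. Put $t_0=t(V_{0,0})$ and $t'=t(V_{-1,-1})$. If $J$ is linear with $J^2=1$ and multiplier $1$, then $t'=t$ and $t_0=T-2t$. If the multiplier is $-1$, then $t'=-t$ and $t_0=T=0$. If $J$ is linear and $J^2$ is a non-square in $E$, then $J$ has trace zero on every stable subspace.

Suppose $E=F$. Then $\fg$ is $S^2V$ or $\Lambda^2V$, according as $\epsilon=1$ or $-1$, and $\theta=\mu\,J\otimes J$ over $\bar F$. Its trace on $\fg_{1,1}=(V_{1,1}\otimes V_{0,0})\oplus(V_{1,0}\otimes V_{0,1})$ is $\mu(tt_0+\epsilon c)$, and its trace on $\fg_{2,2}$ is $\mu(t^2+\epsilon b)/2$. The sum is $\mu t(t+t_0)+\eta w$, as required.

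Suppose $E\neq F$, so that $\fg\otimes E=\mathrm{End}_E(V)$. If $J$ is linear, the two traces are $(t+t')t_0$ and $tt'$, and the sum is $2t(T-t)$. If $J$ is conjugate-linear, $\theta$ is minus the adjoint for $\ip{u}{Jv}$. The summands $\Hom(V_{k,l},V_{i,j})$ that it preserves are those with $(k,l)=(-j,-i)$. Such a summand lies in $\fg_{i+j,i+j}$, and $\theta$ has trace $\eta\dim V_{i,j}$ on it. The sum is $2\eta(b+c)$.
\end{proof}

\begin{defn}
A $J$-stable isotropic subspace $W\neq0$ is of \emph{type I} if $\kappa>0$ and $W$ is a line in $V_+$. It is of \emph{type II} if $\eta=1$ and $T=t(W)=0$.
\end{defn}

\begin{lem}\label{types}
Let $Q$ be the stabilizer of $W$, with $\theta$-stable Levi factor $L=\GL(W)\times G(V')$. The character $\chi_Q$ is the restriction of $|\cdot|_E^\kappa\otimes1$ in type I, and of $|\det|_E^{1/2}\otimes1$ in type II.
\end{lem}

\begin{proof}
For a cocharacter $z$ of $L^\theta$ we have $\ip{\chi_Q}{z}=\frac12\tr(\theta\circ\ad z\,|\,\fu)$. By Lemma \ref{trace}, the two characters agree on the cocharacter of $W$. In type I this suffices, because $G(V')^\theta$ acts on $\fu^\theta$ through its isometric action on $V'\cap V_+$ and trivial summands. It also suffices in type II with $E\neq F$, where $L^\theta$ is an inner form of a general linear group times a semisimple group. In type II with $E=F$, the space $\fu$ is the sum of $W\otimes V'$ and $S^2W$ or $\Lambda^2W$. Since $J$ has trace zero on $W$ and on $V'$, we get $\tr(\theta\circ\ad z\,|\,\fu)=\eta\tr(z\,|\,W)$.
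\end{proof}

\section{The relative discrete series}\label{rds}

\subsection{Construction and formal degrees}
In this subsection $G$ is any connected reductive group with compact centre, $Q=LU$ is critical, and $\tau$ is an irreducible tempered representation of $L$.

\begin{thm}\label{construct}
Let $\ell\in\Hom_{L^\theta}(\tau,1)$. The form $\ell^G$ on $\pi=\iota_Q^G(\tau\nu_Q)$ is square integrable if and only if $\ell$ is square integrable on $L^\theta\bs L$.
\end{thm}

\begin{proof}
By Theorem \ref{KT}(2) and Lemma \ref{cell}(2), it remains to show that $\ell^G$ is decaying when $\ell$ is. Fix a nonzero $\theta$-split $y$, and write $P(y)=MN$. Call $f\in\pi$ \emph{good} if \eqref{decay} holds for it. By Theorem \ref{KT}(1), goodness depends only on the image of $f$ in $\pi_N$. It holds if that image involves only exponents with $\ip{\re\omega}{y}>0$.

A positive multiple $k\nu_Q$ is a $\theta$-invariant rational character of $Q$. Let $\mathcal V$ be the irreducible algebraic representation of $G$ with this highest weight, and let $e$ be a highest vector. The map $Qg\mapsto[g^{-1}e]$ embeds $Q\bs G$ in $\mathbb P(\mathcal V)$. There is an involution $\Theta$ of $\mathcal V$ with $\Theta(ge)=\theta(g)e$. It exchanges the weight spaces $\mathcal V_j$ and $\mathcal V_{-j}$ of $y$. Choose a $\Theta$-invariant norm with $\|x\|=\max_j\|x_j\|$. A vector $x$ that represents a point of $Z=Q\bs QH$ is fixed by $\Theta$, so
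\begin{equation}\label{symm}
\|x_j\|=\|x_{-j}\|\qquad\text{for all }j.
\end{equation}

Let $\Omega\subset Q\bs G$ be the set of points with a nonzero component of weight $\leq0$. It is open and $P(y)$-stable. By Lemma \ref{geom}, the orbits outside $\Omega$ contribute only exponents with $\ip{\re\omega}{y}>0$. It therefore suffices to show that every $f$ supported in $\Omega$ is good. Every point of $\Omega$ is an $N$-translate of a $y$-fixed point, and goodness is $N$-invariant. By a partition of unity, it suffices to treat the $f$ supported in some neighbourhood of each $y$-fixed point $b\in\Omega$.

Suppose $b\in Z$. After conjugating $y$ and translating $f$ by an element of $H$, we may assume that $b=Q$ and that $y$ lies in $L$. Then Lemma \ref{cell}(3) applies.

Suppose $b\notin Z$. Represent $b$ by a vector $x^0\in\mathcal V_i$, where $i\leq0$. Choose $0<\varepsilon<\|x^0\|$ such that the ball $B=\{x:\|x-x^0\|\leq\varepsilon\}$ represents no point of $Z$. We claim that $\dot y^nB$ represents no point of $Z$ for any $n\geq0$. If $x'\in\dot y^nB$, its components of positive weight have norm at most $\varepsilon$. If $x'$ represents a point of $Z$, then by \eqref{symm} so do its components of negative weight. For $i<0$ this contradicts $\|x'_i\|\geq\|x^0\|$. For $i=0$ it gives $x'\in B$, contrary to the choice of $B$. This proves the claim. So if $f$ is supported on the points represented by $B$, then $\pi(\dot y^n)f$ vanishes on $Z$, and $f$ is good.
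\end{proof}

The opposite group $\bar Q$ is critical, with $\nu_{\bar Q}=\nu_Q^{-1}$. Put $\pi'=\iota_{\bar Q}^G(\tilde\tau\nu_Q^{-1})$. Fix Haar measures on $\bar U$, $L$, $U$ and on their $\theta$-fixed subgroups, and give $G$ and $H$ the measures that are the products of these near $1$. Normalize the forms $\ell^G$ as in Lemma \ref{cell}(1). Let $\mathcal Mf(g)=\int_{\bar U}f(ug)\,du$ be the Langlands intertwining operator, and pair its target with $\pi'$ by integration over $U$.

\begin{thm}\label{degree}
Let $\ell$ and $\ell'$ be square integrable forms on $\tau$ and $\tilde\tau$. Define $c$ by
\[
\int_{L^\theta\bs L}\ell(\tau(l)v)\,\ell'(\tilde\tau(l)v')\,dl=c\,\ip{v}{v'} .
\]
Then, for all $f\in\pi$ and $f'\in\pi'$,
\[
\int_{H\bs G}\ell^G(\pi(g)f)\,\ell'^G(\pi'(g)f')\,dg=c\,\ip{\mathcal Mf}{f'} .
\]
\end{thm}

\begin{proof}
Both sides are invariant pairings of $\pi$ and $\pi'$, and such pairings form a line by the Langlands classification. Choose $v,v'$ with $\ip{v}{v'}=1$. Let $K=\bar U_0L_0U_0$ be a compact open subgroup with Iwahori factorization such that $L_0$ fixes $v$ and $v'$. Let $f,f'$ be the $K$-invariant vectors supported on $QK$ and $\bar QK$, with values $v$ and $v'$ at $1$. Then $\ip{\mathcal Mf}{f'}=\vol(\bar U_0)\vol(U_0)$.

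The integrand is supported in $HLK$. Indeed, its first factor is supported in $HQK$, so consider $g\in Q$. If the second factor is nonzero at $g$, then $hg\in\bar QU_0$ for some $h\in H$. Thus $h\in\bar Qu$ for a unique $u\in U$, which must be $\theta$-fixed. Then $ug\in Q\cap\bar QU_0=LU_0$.

An element of $H\cap\bar ULU$ has $\theta$-fixed components. So $L^\theta\bs L/L_0$ injects into $H\bs G/K$, and
\[
\vol(H\bs HlK)=\frac{\vol(\bar U_0)\vol(U_0)\,\vol(L^\theta\bs L^\theta lL_0)}{\vol(\bar U^\theta\cap l\bar U_0l^{-1})\,\vol(U^\theta\cap lU_0l^{-1})}.
\]
By Lemma \ref{cell}(1), the integrand at $l$ is this denominator times $\ell(\tau(l)v)\ell'(\tilde\tau(l)v')$. Summing over $l$ gives $c\vol(\bar U_0)\vol(U_0)$.
\end{proof}

\subsection{Further ingredients}
From now on $G=G(V)$. We write $\times$ and $\rtimes$ for induction from stabilizers of isotropic flags. We need two published results.

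\begin{thm}[{Matringe \cite[Theorem 3.1]{Ma}}]\label{matringe}
Let $\xi$ be an irreducible essentially square integrable representation of $\GL_b(E)$, with $b=b_++b_-\geq2$. If $\xi$ has a nonzero linear form that transforms by a character of $\GL_{b_+}(E)\times\GL_{b_-}(E)$, then $b_+=b_-$.
\end{thm}

\begin{thm}[{M\oe glin \cite{Mo}}]\label{moeglin}
Let $\rho$ and $\sigma_0$ be irreducible supercuspidal representations of $\GL_m(E)$ and of a symplectic, unitary or even special orthogonal group with compact centre. If $\rho\rtimes\sigma_0$ is reducible, then the exponent of $\rho$ lies in $\frac12\Z$.
\end{thm}

The paper \cite{Mo} is written for quasi-split groups. For the other forms, the statement follows from the expression of Plancherel measures by $\gamma$-factors in \cite{CZ1,CZ2}, since a nonzero reducibility point is a pole of the Plancherel measure. We use Theorem \ref{moeglin} only when $\eta=1$.

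\begin{prop}\label{integral}
Suppose that $\eta=1$ and $G\neq\SO_{1,1}$. Let $\pi$ be an RDS, with cuspidal support $\sigma=\rho_1\otimes\dots\otimes\rho_k\otimes\sigma_0$ on $M=\prod\GL(X_i)\times G(V_0)$, where $G(V_0)$ has compact centre. Then the exponents $e_i$ of the $\rho_i$ lie in $\frac12\Z$.
\end{prop}

\begin{proof}
Suppose that one of them, $e$, does not. Let $z_i$ be the cocharacter of $X_i$ in $A_M$. Put $y=\sum c_iz_i$, where $c_i=\pm1$ if $e_i\in\pm e+\Z$, and $c_i=0$ otherwise.

Write $\pi$ as a quotient of $\iota_P^G\sigma$, with $P$ having Levi factor $M$. Let $\alpha$ be a root of $A_M$ with $\ip{\alpha}{y}\neq0$. The rank one induced representation attached to $\alpha$ is irreducible, by \cite{BZ2} if $\alpha$ involves two of the $X_i$, and by Theorem \ref{moeglin} otherwise. So moving $P$ across the wall of $\alpha$ does not change $\iota_P^G\sigma$. We may therefore take $P\subset P(y)$, and we may equally take $P\subset P(-y)$.

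Make either choice, and put the square integrable form on $\iota_P^G\sigma$ in leading position. Since $\sigma$ is supercuspidal, Lemma \ref{orbit} shows that $\theta M=M$. So $\theta$ permutes the $\pm z_i$. Renumber the $X_i$, and replace some by their duals, so that $P$ stabilizes the spaces $W_i=X_1\oplus\dots\oplus X_i$. This does not change $y$.

Let $t_i,w_i$ be the invariants of $W_i$ in Lemma \ref{trace}, and let $m_i=\dim X_i$. Then $w_i-w_{i-1}\in\{0,\pm m_i\}$. Also $t_i=t_{i-1}$, unless $X_i$ is $J$-stable with $t(X_i)\neq0$. In that case $m_i=1$, by Lemma \ref{orbit} and Theorem \ref{matringe}. Subtracting the formulas \eqref{gamma} for $W_i$ and $W_{i-1}$, we find
\[
2\ip{\gamma}{z_i}\in[E:F]\,m_i\Z .
\]
If $\theta z_i=\pm z_j$, then $m_i=m_j$, and Lemma \ref{orbit} for $z_i+\theta z_i$ gives $[E:F]\,m_i(e_i\pm e_j)=2\ip{\gamma}{z_i}$. Hence $e_i\pm e_j\in\Z$, and so $c_i=\mp c_j$. Therefore $\theta y=-y$ and $\ip{\gamma}{y}=0$.

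Proposition \ref{key} now gives $\sum c_im_ie_i<0$ for the first choice of $P$, and $\sum c_im_ie_i>0$ for the second. This is a contradiction.
\end{proof}

The last ingredient concerns the case $\eta=1$, $T>0$. It is proved in \S\ref{spproof}.

\begin{lem}\label{sp}
Let $H=\Sp(V_+)\times\Sp(V_-)$ with $\dim V_+>\dim V_-$. Let $\pi$ be a representation of $\Sp(V)$ of finite length with a nonzero $H$-invariant form. Then there are an isotropic subspace $W\neq0$, with cocharacter $y$, and an exponent $\omega$ of $\pi$ along $P(y)$ such that $\ip{\re\omega}{y}<-\frac12\dim W$.
\end{lem}

\subsection{Exhaustion}
Every standard module of $G$ can be written as
\[
I=\delta_1\times\dots\times\delta_k\rtimes\tau_0,
\]
where the $\delta_i$ are essentially square integrable, of exponents $s_1\geq\dots\geq s_k>0$, and $\tau_0$ is tempered. If $I$ has a nonzero invariant form, then Lemmas \ref{geom} and \ref{sp} give
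\begin{equation}\label{big}
\eta=1\text{ and }T>0\quad\Longrightarrow\quad k\geq1\text{ and }s_1>\tfrac12 .
\end{equation}
For $k\geq1$, write $I=\delta_1\rtimes I'$. The support of a form on $I$ is then a set of isotropic subspaces.

\begin{prop}\label{first}
Suppose that $G\neq\SO_{1,1}$, and let $\lambda\neq0$ be a square integrable form on $\delta_1\rtimes I'$. Every subspace in the support of $\lambda$ is $J$-stable. It is of type I with $s_1=\kappa$, or of type II with $s_1=\frac12$.
\end{prop}

\begin{proof}
The orbit of a $J$-stable subspace is closed, so it suffices to treat a leading orbit. Put $\lambda$ in leading position at $W$. Let $a=\dim W$ and $s=s_1$, and use the notation of Lemma \ref{trace} and its proof. By Proposition \ref{key},
\begin{equation}\label{star}
2as\leq t(T-t)+\eta w,\quad\text{with equality if and only if }JW=W .
\end{equation}

Suppose first that $t(T-t)\leq0$. Since $s>0$ and $w\leq a$, we have $\eta=1$ and $s\leq\frac12$. Then $T=0$ by \eqref{big}. The Langlands quotient of $I$ is an RDS, so $s=\frac12$ by Proposition \ref{integral}. Now \eqref{star} reads $a\leq w-t^2$. This forces equality and $t=0$, so $W$ is of type II.

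Suppose now that $t(T-t)>0$, so that $T>t>0$. By Lemma \ref{orbit}, the Jacquet module of $\delta_1$ along the flag $V_{1,1}\subset V_{1,1}\oplus V_{1,0}\subset W$ is nonzero. By \cite[Proposition 9.5]{Ze} it is irreducible, and its factor $\xi$ on $\GL(V_{1,1})$ is the essentially square integrable representation attached to the top part of the segment of $\delta_1$. Again by Lemma \ref{orbit}, $\xi$ has a nonzero form that transforms by a character of $\GL(V_{1,1})^\theta$. As $t>0$, Theorem \ref{matringe} gives $\dim V_{1,1}=t=1$.

Thus $\delta_1$ is a twist of the Steinberg representation, and $\xi$ is a character of exponent $s+\frac{a-1}2$. Apply Lemma \ref{orbit}, \eqref{gamma} and Lemma \ref{trace} to the cocharacter of the line $V_{1,1}$. They give
\begin{equation}\label{top}
s+\tfrac{a-1}2=\kappa .
\end{equation}
In particular $s\in\frac12\Z$, so $s\geq\frac12$. If $\eta=1$, then $s\geq1$ by \eqref{big}. Since $1\leq w\leq a$, in all cases
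\[
t(T-t)+\eta w=2\kappa+\eta(w-1)=2s+(a-1)+\eta(w-1)\leq2as .
\]
So equality holds in \eqref{star}. Hence $W=V_{1,1}$ is a line in $V_+$, and $s=\kappa$.
\end{proof}

\begin{thm}\label{main}
Let $G=G(V)\neq\SO_{1,1}$. The maps $\ell\mapsto\ell^G$ give an isomorphism
\[
L^2_{\mathrm{disc}}(H\bs G)\cong\bigoplus_Q\bigoplus_\tau m_L(\tau)\,\mathcal L(Q,\tau\nu_Q),
\]
where $Q=LU$ runs over the $H$-classes of critical parabolic subgroups and $\tau$ over the irreducible tempered representations of $L$.

Every $Q$ that contributes is the stabilizer of a $J$-stable isotropic flag $0=W_0\subset\dots\subset W_r\subseteq W$, where $W_i\subset V_+$ has dimension $i$. If $\eta\neq1$, then $W=W_r$. If $\eta=1$, then $r=\kappa$ and $t(W)=r$. In both cases
\[
\nu_Q=|\cdot|_E^{\kappa}\otimes\dots\otimes|\cdot|_E^{\kappa-r+1}\otimes|\det|_E^{1/2}\otimes1 .
\]
\end{thm}

\begin{proof}
Let $\lambda\neq0$ be a decaying $H$-invariant form on $I=\delta_1\times\dots\times\delta_k\rtimes\tau_0$, where for the moment we allow $G=\SO_{1,1}$. We claim that every flag $W_1\subset\dots\subset W_k$ in the support of $\lambda$ has three properties:
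\begin{itemize}
\item it is $J$-stable;
\item each $W_i/W_{i-1}$ is of type I or II in $W_{i-1}^\perp/W_{i-1}$;
\item if $\eta=1$, then $W_k^\perp/W_k$ has $T=0$.
\end{itemize}
We use induction on $k$. For $k=0$ the claim is \eqref{big}. If $G=\SO_{1,1}$ and $k=1$, then $I$ is a non-unitary character, and it has no such $\lambda$. In the other cases $\lambda$ is square integrable, so Proposition \ref{first} writes it as a sum of forms $\ell^G$ attached to subspaces $W_1$ of type I or II. Each $\ell$ is a decaying form on $\delta_1\otimes I'$, by Lemma \ref{cell}(2), and is $G(V')^\theta$-invariant, by Lemma \ref{types}. The induction hypothesis applies to the forms $\ell(v\otimes\cdot)$ on $I'$, and the claim follows from \eqref{orbitint}.

A step of type I requires $T\geq2$, and lowers $T$ by $2$ and $\kappa$ by $1$. A step of type II requires $\eta=1$ and $T=\kappa=0$, and preserves these values. So all steps of type I come first. Merging the steps of type II gives a flag as in the statement. Its stabilizer is conjugate to the parabolic subgroup in the Langlands datum of $I$.

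It follows that $\lambda=\sum\ell_Q^G$, where $Q$ runs over some $H$-classes of such stabilizers. Each nonzero $\ell_Q$ is decaying, by Lemma \ref{cell}(2), so $\theta$ is trivial on $A_L$. By Lemma \ref{types} and the transitivity of modular characters, $Q$ is critical with the stated $\nu_Q$. Comparing the actions of $A_L$ shows that the Langlands datum is $(Q,\tau\nu_Q)$ with $\tau$ tempered, and $\ell_Q$ is a square integrable form on $\tau$.

Conversely, every such sum is square integrable by Theorem \ref{construct}, and distinct classes of $Q$ give forms with disjoint supports. This computes $\Hom_G(I,L^2(H\bs G))$, which is the multiplicity space of the Langlands quotient of $I$.
\end{proof}

\subsection{Limits of the classification}\label{limits}
Let $\mathbb H$ denote a hyperbolic plane. Consider two spaces $V=V_+\oplus V_-$ over a division algebra $D$, and let $H=\Un(V_+)\times\Un(V_-)\subset G=\Un(V)$.
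\begin{enumerate}
\item[(a)] $D$ is a quadratic extension of $F$, and $V_+=\mathbb H\oplus\langle\alpha\rangle$, $V_-=\langle-\alpha\rangle$ are Hermitian.
\item[(b)] $D$ is the quaternion algebra, and $V_+=\mathbb H\oplus\langle\alpha,\beta\rangle$, $V_-=\langle-\alpha\rangle$ are skew-Hermitian, with $\langle\alpha,\beta\rangle$ anisotropic. Here $G$ is a form of $\SO_{10}$.
\end{enumerate}
Write $|\cdot|$ for $|\cdot|_D$ in (a) and for $|\mathrm{Nrd}|_F$ in (b). Let $Q$ be the stabilizer of an isotropic plane. Let $\sigma$ be the representation $\St$ of $\GL_2(D)$ in (a), and $\St\,|\cdot|^{1/2}\otimes1$ in (b).

\begin{prop}
No conjugate of $Q$ is $\theta$-stable, but $\iota_Q^G\sigma$ has a nonzero square integrable form. Thus in \textup{(a)} there is a tempered RDS that is not obtained from a discrete series of the Levi factor of a critical parabolic subgroup. In \textup{(b)} the decomposition of Theorem \ref{main} fails.
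\end{prop}

\begin{proof}
Since $V_+$ is a hyperplane of Witt index one, every isotropic plane has the form $eD\oplus(v_++v_-)D$. Here $v_-$ is the given generator of $V_-$, the vector $e\in V_+$ is isotropic, and $v_+\in V_+\cap e^\perp$ satisfies $\ip{v_+}{v_+}=\alpha$. No such plane is $J$-stable, and $H$ permutes them transitively by Witt's theorem.

In dimension $n$, the stabilizer of an isotropic line has modular character $|\cdot|^{2\rho(n)}$, where $\rho(n)=\frac{n-1}2$ in (a) and $\rho(n)=n-\frac32$ in (b). Let $n=\dim V$ and $\kappa=\rho(n-2)$, so that $\kappa=\frac12$ in (a) and $\kappa=\frac32$ in (b). The minimal Jacquet module of $\sigma$ is $|\cdot|^\kappa\otimes|\cdot|^{-1/2}$. The group $Q\cap H$ stabilizes $eD$. It is generated by $D^\times$, a compact group, and the unipotent radical of the stabilizer of $eD$ in $H$. Since $\kappa+\rho(n)=2\rho(n-1)$, the projection of $\sigma$ to its Jacquet module lies in $\Hom_{Q\cap H}(\delta_Q^{1/2}\sigma,\delta_{Q\cap H})$. So \eqref{orbitint} defines a nonzero form $\lambda$.

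As $V_-$ is a line, a nonzero $\theta$-split $y$ has centralizer $D^\times\times\Un(V_0)$ with $V_0\subset V_+$. The form $\lambda_N$ is $\Un(V_0)$-invariant, and the trivial representation of $\Un(V_0)$ has Jacquet module $|\cdot|^{-\kappa}$. By the Geometric Lemma, the exponents of $\iota_Q^G\sigma$ along a minimal parabolic subgroup are
\[
(\kappa,-\tfrac12),\quad(\kappa,\tfrac12),\quad(\tfrac12,\kappa),\quad(\tfrac12,-\kappa).
\]
Those that end in $-\kappa$ begin with $\frac12>0$. So $\lambda$ is square integrable by Theorem \ref{KT}. The last two assertions follow from the uniqueness of the inducing discrete series and of the Langlands datum.
\end{proof}

\section{Two technical proofs}\label{technical}

\subsection{Proof of Proposition \ref{key}}\label{keyproof}
Suppose that $\theta y\neq y$, and write $\pi=\iota_Q^G\sigma$. We bound one relative matrix coefficient from below along the powers of $\dot y^{-1}$.

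Choose $v$ with $\ell(v)=1$. We use compact open subgroups $\exp\Lambda$, where $\Lambda\subset\fg$ is a small $\theta$-stable lattice that is the sum of its intersections with the weight spaces of $A_0$. They have Iwahori factorizations. Fix one such group $K'$ for which $QK'\subset\Omega$ and $K'\cap Q$ fixes $v$. The orbit $Q\bs QH$ is homeomorphic to $(Q\cap H)\bs H$. So there is a smaller such group $K=\exp\Lambda$ with $H\cap QK\subset(Q\cap H)(K'\cap H)$.

Let $f$ be the $K$-invariant vector supported on $QK$ with $f(1)=v$. By the choice of $K$, we have $\ell(f(h))\geq0$ for all $h\in H$. Put $\varphi(g)=\lambda(\pi(g)f)$ and $K_n=\dot y^{-n}K\dot y^n$ for $n\geq0$. Then $QK_n\subset QK$, and
\[
\pi(\dot y^{-n})f=(\delta_Q^{1/2}\omega)(\dot y^{-n})\,1_{QK_n}f .
\]
This vector is $K_n$-invariant. Keeping only the part of \eqref{orbitint} over $(Q\cap H)(K_n\cap H)$ gives
\[
|\varphi(\dot y^{-n})|\geq\big|(\delta_Q^{1/2}\omega)(\dot y^{-n})\big|\,\frac{\vol_H(K_n\cap H)}{\vol_{Q\cap H}(K_n\cap Q\cap H)} .
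\]
Also $\vol(H\bs H\dot y^{-n}K)=\vol(K)/\vol_H(K_n\cap H)$. Therefore
\begin{equation}\label{mass}
\int_{H\bs H\dot y^{-n}K}|\varphi|^2\ \gg\ q^{2n\ip{\re\omega}{y}}\,\delta_Q(\dot y^{-n})\,\frac{\vol_H(K_n\cap H)}{\vol_{Q\cap H}(K_n\cap Q\cap H)^2}.
\end{equation}

We compute the volumes on Lie algebras, where $\exp$ has unit Jacobian on all conjugates of $\Lambda$. Let $S$ be the operator that acts on $\fg_{i,j}$ by $\min(i,j)$, and let $S_+=\max(S,0)$. Both commute with $\theta$. If $\Lambda_n=\mathrm{Ad}(\dot y^{-n})\Lambda$, then $\Lambda_n\cap\theta\Lambda_n=\varpi^{-nS}\Lambda$. The algebra $\fq\cap\theta\fq$ contains the positive eigenspaces of $S$ and lies in the sum of the non-negative ones. Hence
\[
\vol_H(K_n\cap H)\asymp q^{n\tr(S\,|\,\fh)},\qquad\vol_{Q\cap H}(K_n\cap Q\cap H)\asymp q^{n\tr(S_+\,|\,\fh)} .
\]
Let $d_{i,j}=\dim\fg_{i,j}$, so that $d_{i,j}=d_{j,i}=d_{-i,-j}$. These symmetries give
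\[
\sum|\min(i,j)|\,d_{i,j}=\sum|\max(i,j)|\,d_{i,j}=\sum|i|\,d_{i,j}=2\log_q\delta_Q(\dot y^{-1}).
\]
The trace of $\theta$ is the same on $\fg_{i,i}$ and on its dual $\fg_{-i,-i}$. Since $2S_+-S$ acts on $\fg_{i,j}$ by $|\min(i,j)|$, formula \eqref{gamma} gives
\begin{align*}
\tr(2S_+-S\,|\,\fh)&=\tfrac12\sum|\min(i,j)|\,d_{i,j}+\tfrac12\sum|i|\tr(\theta\,|\,\fg_{i,i})\\
&=\log_q\delta_Q(\dot y^{-1})+2\ip{\gamma}{y}.
\end{align*}
So the right side of \eqref{mass} has order $q^{2n\ip{\re\omega-\gamma}{y}}$.

For $g=\dot y^{-n}$, the elements $\theta(g)^{-1}g=(\theta y-y)(\varpi)^n$ are unbounded. So the sets $H\bs H\dot y^{-n}K$ leave every compact subset of $H\bs G$. As $\varphi\in L^2(H\bs G)$, the left side of \eqref{mass} tends to $0$. Hence $\ip{\re\omega}{y}<\ip{\gamma}{y}$. \qed

\subsection{Proof of Lemma \ref{sp}}\label{spproof}
We use successive Fourier expansions, in the manner of \cite{AGR,DP}, and keep track of the action of a torus. Let $\dim V_\pm=2m_\pm$ and $m=m_++m_-$. Choose mutually orthogonal hyperbolic pairs $(e_j,e_j^*)$, for $1\leq j\leq2m_-+1$, lying in $V_+$ for odd $j$ and in $V_-$ for even $j$. We use the following notation.
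\begin{itemize}
\item $V_j$ is the orthogonal complement of the first $j$ pairs, and $y_j$ is the corresponding cocharacter of the span of $e_1,\dots,e_j$.
\item $d_j$ is the dimension of the space $V_{j-1}\cap V_\pm$ that contains $e_j$. The sequence $d_1,d_2,\dots$ is $2m_+,\,2m_-,\,2m_+-2,\,2m_--2,\dots$.
\item $U_j$ is the unipotent radical of the stabilizer of $Fe_j$ in $\Sp(V_{j-1})$. Put $L_j=y_j(F^\times)\times\Sp(V_j)$ and $R_j=L_jU_j$.
\end{itemize}
Fix a nontrivial character $\psi$ of $F$. For $j\leq2m_-$, the character $\psi_j(u)=\psi(\ip{ue_{j+1}}{e_j^*})$ of $U_j$ has stabilizer $R_{j+1}$ in $L_j$. Put $\pi_1=\pi$, and let $\pi_{j+1}$ be the unnormalized $(U_j,\psi_j)$-coinvariants of $\pi_j$. This is a representation of $R_{j+1}$.

Suppose that $\pi_j$ has a nonzero form $\lambda_j$ that is invariant under $H\cap\Sp(V_j)U_j$ and transforms under $y_j(x)$ by $|x|^{c_j}$. This holds for $j=1$, with $c_1=0$. If $j=2m_-+1$, then $U_j\subset H$, so $\lambda_j$ is $U_j$-invariant. Otherwise, the characters of $U_j$ trivial on $U_j\cap H$ form the symplectic space of dimension $d_{j+1}$ that contains $e_{j+1}$. The group $L_j\cap H$ is transitive on the nontrivial ones. This gives an exact sequence of unnormalized coinvariants
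\[
0\to\operatorname{c-ind}_{R_{j+1}\cap H}^{L_j\cap H}\pi_{j+1}\to(\pi_j)_{U_j\cap H}\to(\pi_j)_{U_j}\to0 .
\]
The modular character of $R_{j+1}\cap H$ at $y_{j+1}(x)$ is $|x|^{d_{j+1}}$. So either $\lambda_j$ is $U_j$-invariant, or Frobenius reciprocity gives a nonzero $\lambda_{j+1}$ with $c_{j+1}=c_j+d_{j+1}$.

Hence $\lambda_k$ is $U_k$-invariant for some $k\leq2m_-+1$. As a form on $\pi$, it is invariant under the unipotent radical of $P(y_k)$. After normalization, it gives an exponent $\omega$ with
\[
\ip{\re\omega}{y_k}=\sum_{j=2}^kd_j-\sum_{j=1}^k(m-j+1)=
\begin{cases}b-m&\text{if }k=2b+1,\\ b-2m_+&\text{if }k=2b.\end{cases}
\]
Since $b\leq m_-<m_+$, both values are less than $-k/2$. \qed

\end{document}
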